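\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{{\rm op}}
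\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Non-invariance of free entropy dimension]
{Noncommutative kernels and the non-invariance of non-microstates free entropy dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voiculescu's free entropy dimension has a microstates version $\delta_0$ and a non-microstates version $\delta^*$. The first has been known since the 1990s to depend only on the algebra generated by the given selfadjoint operators and on its trace. We show that the corresponding invariance problem for $\delta^*$ has a negative answer. There are tuples in Connes-embeddable von Neumann algebras with arbitrarily large $\delta^*$, for which $\delta^*$ drops to at most $5$ when four of the entries are multiplied by a positive constant. Consequently $\delta^*-\delta_0$ is unbounded on embeddable tuples. The lower bound comes from a free cumulant estimate for a semicircular perturbation, and the upper bound comes from Kazhdan's property~(T).
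\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:Intro}

This paper addresses the problem of whether the non-microstates free entropy dimension is an algebraic invariant.

Let $X=(X_1,\dots,X_m)$ be a tuple of selfadjoint elements of a tracial von Neumann algebra, and let $S$ be a semicircular family free from $X$. Voiculescu introduced the microstates free entropy $\chi$ in \cite{V2} and the non-microstates free entropy $\chi^*$ in \cite{V5}; see \cite{VSurvey} for a survey. Each gives rise to a notion of dimension. The \textbf{non-microstates free entropy dimension} is
\begin{equation}\label{defdelta}
 \delta^*(X)=m+\limsup_{\eps\to0}\frac{\chi^*(X+\eps S)}{|\log\eps|},
\end{equation}
and its microstates counterpart $\delta_0$ is defined in \cite{V3}. Voiculescu proved in \cite{VIMRN} that $\delta_0(X)=\delta_0(X')$ whenever $X$ and $X'$ generate the same algebra, no closure being taken. The \textbf{algebraic invariance problem} asks whether the same holds for $\delta^*$. Several results have pointed toward a positive answer:
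\begin{itemize}
\item Mineyev and Shlyakhtenko \cite{MS} proved invariance for group algebras. Every selfadjoint generating tuple of ${\mathbb C}G$ has $\delta^*=\beta_1^{(2)}(G)-\beta_0^{(2)}(G)+1$.
\item In general $\delta^*$ lies between two algebraic invariants, the free Stein dimension of Charlesworth and Nelson \cite{CN} and the homological quantity $\Delta$ of Connes and Shlyakhtenko \cite{CS}.
\item Biane, Capitaine and Guionnet \cite{BCG} proved that $\chi\le\chi^*$, so that $\delta_0\le\delta^*$. Equality would transfer invariance from $\delta_0$ to $\delta^*$.
\end{itemize}

The two entropies are now known to differ. The negative solution of the Connes embedding problem \cite{MIP} produces tuples with no microstates at all. More recently, a preprint of OpenAI \cite{OAI} constructed a tuple with $-\infty<\chi(X)\le\chi^*(X)-\frac12$; see also the subsequent paper of Jekel \cite{Jekel}. A bounded gap between entropies, however, disappears in the limit \eqref{defdelta}. To affect the dimension one needs a gap of order $|\log\eps|$ for one fixed finite tuple. To our knowledge the invariance problem has remained open, even for linear changes of generators.

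We show that the answer is negative already for diagonal changes of generators (see Theorem \ref{T:main} below). There is an absolute constant $c>0$ such that, for every perfect square $n$, some tuple $X=(F_1,F_2,F_3,A,Z_1,\dots,Z_n)$ satisfies
\[
 \delta^*(X)\ge cn,\qquad
 \delta^*(\lambda F_1,\lambda F_2,\lambda F_3,\lambda A,Z_1,\dots,Z_n)\le5
 \quad\text{for all large }\lambda .
\]
The tuple lies in a Connes-embeddable algebra and has $1\le\delta_0(X)\le5$. Thus the two dimensions differ even when microstates exist.

The proof regards $\delta^*(X)$ as an average, over all scales $\eps$, of the error made in estimating $X$ from $X+\eps S$. Each $Z_i$ is a lacunary series whose terms are large matrices over free copies of the group factor of $SL_3(\bbZ)$. The element $A$ stores the generators of these copies, and $F_1,F_2,F_3$ serve to locate the matrix entries. For $\lambda=1$, each term of the series remains hard to estimate until it is comparable to the noise. For large $\lambda$ the generators become visible earlier. Property (T) then determines the corresponding term, up to a quadratic error and a bimodule of small dimension.

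One step of the lower bound is phrased in the language of noncommutative reproducing kernel Hilbert spaces, in the sense of Ball, Marx and Vinnikov \cite{BMV, BV}. A Kolmogorov decomposition of a positive noncommutative kernel presents its Hilbert space as a lifted norm space, and domination between kernels gives contractive inclusion between the spaces. We use Bessel's inequality, stated in these terms, to map $L^2(W^*(X+S))$ contractively into the Fock space, where correlation with a given operator becomes a pairing with a series of free cumulants. In this way polynomial estimators of all degrees are controlled at once.

The cumulant identity that we need is not new. A noncommutative Stein identity of this kind is implicit in \cite{OAI} and is isolated in \cite{Jekel}, where it is used to bound free Fisher information. A commutative relative is the low-degree bound of Schramm and Wein \cite{SW}. The upper bound uses averaging in the basic construction, which goes back to Christensen \cite{Chr79} and underlies Popa's intertwining technique \cite{Popa}. It also uses a dimension count in the spirit of \cite{CS}. Property (T) was used to bound $\delta_0$ by Jung and Shlyakhtenko \cite{JS}.

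Section \ref{S:prelim} collects background. Section \ref{S:result} states the main result and constructs the tuple. The two bounds are proved in Sections \ref{S:RKHS} and \ref{S:T}, and Section \ref{S:cons} draws some consequences.

\section{Free products and free entropy}\label{S:prelim}

\subsection{Free products}\label{S:free}

We refer to \cite{VDN, NS} for free probability and to \cite{AP} for finite von Neumann algebras. Algebras carry a faithful normal tracial state $\tau$, and subalgebras are unital von Neumann subalgebras. We write $E_\cN$ for the trace-preserving conditional expectation onto $\cN$. Distances in $L^2$-norm and in operator norm are denoted by $\dist_2$ and $\dist_\infty$. A \textbf{semicircular family} is a free family of semicircular elements of mean $0$ and variance $1$; each has norm $2$. The \textbf{coarse} $\cP$--$\cQ$ bimodule is $L^2(\cP)\otimes L^2(\cQ)$. We use the following standard facts.
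\begin{itemize}
\item[(F1)] If $\cP$ and $\cQ$ are free and $\cP_0\subset\cP$, then $E_{\cP_0\vee\cQ}(x)=E_{\cP_0}(x)$ for $x\in\cP$.
\item[(F2)] If $\cR=\cP*\cQ*\cR_0$, then $L^2(\cR)$ is a multiple of the coarse $\cP$--$\cQ$ bimodule, and $L^2(\cR)\ominus L^2(\cP)$ is a multiple of the coarse $\cP$--$\cP$ bimodule.
\item[(F3)] If $v_1,\dots,v_m$ is a semicircular family, then $\|\sum_\beta v_\beta\otimes v_\beta^\op\|\le4\sqrt m$ in the spatial tensor product.
\end{itemize}
The first two follow from the decomposition of a free product into reduced words. For the third, write $v_\beta=\ell_\beta+\ell_\beta^*$ in the first factor, where the $\ell_\beta$ are creation operators on the full Fock space, and use $\|\sum\ell_\beta\otimes a_\beta\|^2=\|\sum a_\beta^*a_\beta\|$.

\subsection{Matrix coordinates}\label{S:coord}

Let $\cB\cong M_N({\mathbb C})$ be a subalgebra of $\cM$. Every intermediate subalgebra $\cN$ factors as $\cB\otimes\cN^\flat$, where $\cN^\flat=\cB'\cap\cN$. Fix a $\tau$-orthonormal basis $b_1,\dots,b_{N^2}$ of $\cB$ consisting of selfadjoint elements, so that $\|b_\alpha\|\le\sqrt N$. The \textbf{coordinates} of $Y\in\cM$ are the elements $Y_\alpha=N(\tau\otimes{\rm id})(b_\alpha Y)$ of $\cM^\flat$. They satisfy
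\begin{equation}\label{coord}
 Y=\frac1N\sum_\alpha b_\alpha Y_\alpha,\qquad
 \|Y\|_2^2=\frac1{N^2}\sum_\alpha\|Y_\alpha\|_2^2,\qquad
 \|Y_\alpha\|\le N\|Y\| .
\end{equation}
Two more standard facts are needed.
\begin{itemize}
\item[(F4)] Subalgebras $\cN_i\supset\cB$ are free with amalgamation over $\cB$ if and only if the $\cN_i^\flat$ are free.
\item[(F5)] The coordinates of a semicircular family which is free from $\cB$ form, taken all together, a semicircular family.
\end{itemize}
The normalization in (F5) reflects the identity $N^{-2}\sum_\alpha b_\alpha bb_\alpha=\tau(b)1$ for $b\in\cB$.

\subsection{Free entropy dimension}\label{S:dim}

Given $X=(X_1,\dots,X_m)$ and $\eps>0$, put $\cN=W^*(X+\eps S)$. Define the \textbf{estimation error}
\begin{equation}\label{Psi}
 \Psi_X(\eps)=\sum_{i=1}^m\dist_2(S_i,\cN)^2
 =\frac1{\eps^2}\sum_{i=1}^m\dist_2(X_i,\cN)^2 .
\end{equation}
By \cite{V5} the conjugate variables of $X+\eps S$ are $\eps^{-1}E_\cN(S_i)$. Hence the free Fisher information satisfies $\eps^2\Phi^*(X+\eps S)=m-\Psi_X(\eps)$. By definition,
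\begin{equation}\label{chi}
 \chi^*(Y)=\frac12\int_0^\infty\Big(\frac m{1+t}-\Phi^*(Y+\sqrt t\,S')\Big)dt+\frac m2\log(2\pi e),
\end{equation}
where $S'$ is a semicircular family free from $Y$. This is finite for $Y=X+\eps S$. Subtracting two instances of \eqref{chi} gives
\begin{equation}\label{chiPsi}
 \chi^*(X+\eps S)=\chi^*(X+S)+m\log\eps+\int_\eps^1\Psi_X(t)\,\frac{dt}t ,
\end{equation}
and therefore
\begin{equation}\label{deltaPsi}
 \delta^*(X)=\limsup_{\eps\to0}\frac1{|\log\eps|}\int_\eps^1\Psi_X(t)\,\frac{dt}t .
\end{equation}

\section{Dependence of the dimension on the generators}\label{S:result}

\subsection{Main result}

We call a tracial von Neumann algebra \textbf{embeddable} if it embeds, preserving the trace, in an ultrapower of the hyperfinite ${\rm II}_1$ factor.

\begin{theorem}\label{T:main}
There is an absolute constant $c>0$ with the following property. For every perfect square $n$ there is a tuple
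\[
 X=(F_1,F_2,F_3,A,Z_1,\dots,Z_n)
\]
of selfadjoint elements of an embeddable von Neumann algebra such that, with $X^\lambda=(\lambda F_1,\lambda F_2,\lambda F_3,\lambda A,Z_1,\dots,Z_n)$, the following hold.
\begin{enumerate}
\item We have $\int_\eps^1\Psi_X(t)\,dt/t\ge cn|\log\eps|-O(1)$ as $\eps\to0$. In particular $\delta^*(X)\ge cn$.
\item There is a $\lambda_0\ge1$ such that $\Psi_{X^\lambda}(\eps)\le5$ for all $\lambda\ge\lambda_0$ and all $\eps>0$. In particular $\delta^*(X^\lambda)\le5$ for $\lambda\ge\lambda_0$.
\end{enumerate}
Thus $\delta^*$ is determined neither by the algebra that a tuple generates nor by its linear span.
\end{theorem}

We construct $X$ in the next two subsections. Statement (1) is proved in Section \ref{S:RKHS} and statement (2) in Section \ref{S:T}.

\subsection{The building block}\label{S:block}

Let $\Gamma=SL_3(\bbZ)$, and let $Q$ be its group von Neumann algebra. Fix a finite generating set $\Sigma$ of $\Gamma$. We use three classical properties of $\Gamma$ (see \cite{BHV, AP}).
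\begin{itemize}
\item It has property (T). Thus there is a constant $C_\Gamma$ such that, for every unitary representation $\pi$ and every vector $\xi$,
\begin{equation}\label{Kazhdan}
 \|\xi-\xi^\Gamma\|\le C_\Gamma\max_{g\in\Sigma}\|\pi(g)\xi-\xi\| ,
\end{equation}
where $\xi^\Gamma$ is the projection of $\xi$ onto the invariant vectors.
\item Its nontrivial conjugacy classes are infinite.
\item It contains a free group of infinite rank. Hence $Q$ contains an infinite semicircular family $v_1,v_2,\dots$.
\end{itemize}
Let $h_1,\dots,h_k\in Q$ be the real and imaginary parts of the elements of $\Sigma$. These are selfadjoint contractions.

For a positive integer $L$, let $P(L)=Q_1*\dots*Q_L$ be the free product of $L$ copies of $Q$. Write $h_{l,a}$ and $v_{l,\beta}$ for the copies of $h_a$ and $v_\beta$ in $Q_l$, and set
\begin{equation}\label{zeta}
 \zeta_\beta=\frac1{\sqrt L}\sum_{l=1}^Lv_{l,\beta},\qquad 1\le\beta\le L^2 .
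\end{equation}
Then $\tau(\zeta_\beta)=0$ and $\|\zeta_\beta\|_2=1$. Note that there are $L^2$ elements $\zeta_\beta$ but only $kL$ elements $h_{l,a}$.

\subsection{Construction of the tuple}\label{S:constr}

Let $\bbZ_2$ be the group of $2$-adic integers $\omega=\sum_{i\ge0}\omega_i2^i$, with Haar measure. Let $B=L^\infty(\bbZ_2)\rtimes\bbZ$ be the crossed product by $\omega\mapsto\omega+1$, with implementing unitary $U$. Put
\[
 F_1(\omega)=\sum_{i\ge0}\omega_i4^{-i},\qquad F_2={\rm Re}\,U,\qquad F_3={\rm Im}\,U .
\]

Write $n=\nu^2$ and fix $j_0$ with $2^{j_0}\ge16k\nu$. For $j\ge j_0$ set
\begin{equation}\label{param}
 N_j=16^j,\qquad L_j=\nu N_j,\qquad \rho_j=N_j^{-10}.
\end{equation}
Let $p_j$ be the indicator function of $N_j\bbZ_2$. The elements $U^ap_jU^{-b}$, for $0\le a,b<N_j$, are matrix units for a unital subalgebra $B_j\cong M_{N_j}({\mathbb C})$ of $B$.

Let $q_j$ be the indicator function of $2^{j-1}+2^j\bbZ_2$. The projections $q_j$ are mutually orthogonal, $q_j\in B_j$, and $q_jB_jq_j$ has dimension $64^j\ge kL_j$. Choose a selfadjoint orthonormal basis $(b_{j,\alpha})_\alpha$ of $B_j$ which has $kL_j$ distinguished members $b_{j,\alpha(l,a)}$ lying in $q_jB_jq_j$.

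Let $P_j$ be a copy of $P(L_j)$, and form the amalgamated free products
\[
 M_j=(B_j\otimes P_j)*_{B_j}B,\qquad M=M_{j_0}*_BM_{j_0+1}*_B\cdots .
\]
The algebra $Q$ is embeddable because $\Gamma$ is residually finite. Embeddability is preserved by free products amalgamated over hyperfinite algebras \cite{BDJ} and by increasing unions. Hence $M$ is embeddable.

Since $L_j^2=nN_j^2$, we may label the elements \eqref{zeta} of $P_j$ as $\zeta^{(j)}_{i,\alpha}$, with $1\le i\le n$ and $1\le\alpha\le N_j^2$. Define selfadjoint elements of $B_j\otimes P_j$ by
\[
 A_j=\frac1{N_j}\sum_{l,a}b_{j,\alpha(l,a)}\,h^{(j)}_{l,a},\qquad
 Z_{j,i}=\frac1{N_j}\sum_\alpha b_{j,\alpha}\,\zeta^{(j)}_{i,\alpha}.
\]
We have $A_j=q_jA_jq_j$ and $\|Z_{j,i}\|_2=1$. The triangle inequality gives $\|A_j\|\le k\nu N_j^{1/2}$ and $\|Z_{j,i}\|\le2\nu^{1/2}N_j^2$. Thus the series
\[
 A=\sum_{j\ge j_0}\rho_jA_j,\qquad Z_i=\sum_{j\ge j_0}\rho_jZ_{j,i}
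\]
converge in norm. This defines $X$.

Finally let $S=(S_1,\dots,S_{n+4})$ be a semicircular family, and put $\cM=M*W^*(S)$. Let $M^{(j)}$ be the algebra generated by all $M_{j'}$ with $j'\ne j$; it contains $B$. By associativity of amalgamated free products, the three algebras $B_j\otimes P_j$, $M^{(j)}$ and $B_j\vee W^*(S)$ are free over $B_j$. Taking relative commutants of $B_j$ and using (F4) and (F5), we obtain
\begin{equation}\label{split}
 \cM^\flat=P_j*(M^{(j)})^\flat*W^*\big(S_{i,\alpha}\colon i\le n+4,\ \alpha\le N_j^2\big),
\end{equation}
where the coordinates $S_{i,\alpha}$ form a semicircular family.

\section{Reproducing kernel Hilbert spaces and the lower bound}\label{S:RKHS}

\subsection{The kernel of a semicircular perturbation}

We recall the formal version of the theory; see \cite[Sections 3.2, 3.5 and 4.2]{BMV} and \cite{BV}. Let $\fa,\fb$ range over words in the letters $1,\dots,m$, and let $\fb^\top$ denote the reversed word. Let $\bH(z)=\sum_\fa\bH_\fa z^\fa$ be a power series in noncommuting indeterminates whose coefficients are bounded functionals on a Hilbert space $\cX$. The kernel with \textbf{Kolmogorov decomposition}
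\[
 K(z,w)=\bH(z)\bH(w)^*=\sum_{\fa,\fb}\bH_\fa\bH_\fb^*\,z^\fa\overline w^{\fb^\top}
\]
is the reproducing kernel of the \textbf{lifted norm space}
\[
 \cH(K)=\{\bH(z)\xi\colon\xi\in\cX\},\qquad
 \|\phi\|_{\cH(K)}=\min\{\|\xi\|\colon\phi=\bH(z)\xi\}.
\]
The \textbf{Szeg\H{o} kernel} $K_{\rm Sz}=\sum_\fa z^\fa\overline w^{\fa^\top}$ gives the Fock space of series with square-summable coefficients. The space $\cH(K)$ is contractively contained in $\cH(K_{\rm Sz})$ exactly when $K_{\rm Sz}-K$ is a positive kernel.

Now let $x=(x_1,\dots,x_m)$ be a selfadjoint tuple in an algebra $\cP$, and let $s$ be a semicircular family free from $\cP$. Put $y=x+s$ and $\cN=W^*(y)$. Realize $s_i=\ell_i+\ell_i^*$ on the full Fock space, with vacuum $\Omega$ and standard basis $(e_\fa)$. Let $W_\fa$ be the polynomial in $s$ with $W_\fa\Omega=e_\fa$. The $W_\fa$ are orthonormal in $L^2$. We take
\[
 \cX=L^2(\cN),\qquad \bH_\fa\xi=\langle\xi,W_\fa\rangle,\qquad K=\bH(z)\bH(w)^* .
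\]
For $\fa=i_1\cdots i_r$, let $\kappa(a,x_\fa)$ denote the free cumulant $\kappa_{r+1}(a,x_{i_1},\dots,x_{i_r})$.

\begin{theorem}\label{T:kernel}
With this notation, the following hold.
\begin{enumerate}
\item $\cH(K)$ is contractively contained in $\cH(K_{\rm Sz})$.
\item If $f$ is a noncommutative polynomial, then so is $\bH(z)f(y)$, and
\[
 \tau(af(y))=\sum_\fa\kappa(a,x_\fa)\,\bH_\fa f(y)\quad\text{for all }a\in\cP .
\]
\item For every $a\in\cP$ we have $\|E_\cN(a)\|_2^2\le\sum_\fa|\kappa(a,x_\fa)|^2$.
\end{enumerate}
\end{theorem}

Statement (2) is a form of the Stein identity credited in the Introduction. We include a proof.

\begin{proof}
The coefficient matrix of $K_{\rm Sz}-K$ is the Gram matrix of the vectors $W_\fa-E_\cN(W_\fa)$. It is therefore positive, which gives (1).

For a tuple $u$, a word $\fa=i_1\cdots i_r$ and a monomial $f$, put
\[
 D^u_\fa(f)=\sum_{f=f_0z_{i_1}f_1\cdots z_{i_r}f_r}\tau(f_0(u))\cdots\tau(f_r(u)),
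\]
where the sum runs over factorizations into monomials. Extend $D_\fa^u$ linearly. In the moment-cumulant formula, group the noncrossing partitions according to the block containing the first point. This gives, for any element $b$,
\begin{equation}\label{firstblock}
 \tau(bf(u))=\sum_\fb\kappa(b,u_\fb)\,D^u_\fb(f).
\end{equation}

Next expand $f(s)\Omega$ in creation and annihilation operators, and group the terms according to which creation operators are never cancelled. This gives $\tau(W_\fa^*f(s))=D^s_\fa(f)$. Compare this with \eqref{firstblock} for $b=W_\fa^*$ and $u=s$. Since $D^s_\fb(z^\fc)=\delta_{\fb,\fc}$ whenever $|\fc|\le|\fb|$, induction on $|\fb|$ shows that $\kappa(W_\fa^*,s_\fb)=\delta_{\fa,\fb}$.

Mixed cumulants of $\cP$ and $W^*(s)$ vanish. Hence $\kappa(W_\fa^*,y_\fb)=\delta_{\fa,\fb}$ and $\kappa(a,y_\fb)=\kappa(a,x_\fb)$. Now apply \eqref{firstblock} with $u=y$. The choice $b=W_\fa^*$ gives $\bH_\fa f(y)=D_\fa^y(f)$, which vanishes for $|\fa|>\deg f$. The choice $b=a$ then gives (2).

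Finally, by (2), the Cauchy--Schwarz inequality and (1),
\[
 |\tau(af(y))|^2\le\Big(\sum_\fa|\kappa(a,x_\fa)|^2\Big)\|\bH(z)f(y)\|^2_{\cH(K)}
 \le\Big(\sum_\fa|\kappa(a,x_\fa)|^2\Big)\|f(y)\|_2^2 .
\]
Polynomials in $y$ are dense in $L^2(\cN)$, so (3) follows.
\end{proof}

\subsection{Application to the building block}

Set $C_0=256(k+4)$ and $\sigma_0=1/(2C_0)$. The essential point of the next result is that $\sigma_0$ does not depend on $L$.

\begin{proposition}\label{P:hard}
Let $x$ be the tuple in $P(L)$ consisting of all the $h_{l,a}$ and all the $\zeta_\beta$. Let $s$ be a semicircular family free from $P(L)$, and let $0<\sigma\le\sigma_0$. Then
\[
 \sum_{\beta=1}^{L^2}\dist_2\big(\zeta_\beta,W^*(\sigma x+s)\big)^2\ge\frac{L^2}2 .
\]
\end{proposition}

\begin{proof}
Consider first the tuple $u=(h_1,\dots,h_k,L^{-1/2}v_1,\dots,L^{-1/2}v_{L^2})$ in a single copy of $Q$. By (F3), the operator $\Theta=\sum_iu_i\otimes u_i^\op$ has norm at most $k+4$. Therefore
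\[
 \sum_{i_1,\dots,i_r}|\tau(u_{i_1}\cdots u_{i_r})|^2=(\tau\otimes\tau)(\Theta^r)\le(k+4)^r .
\]
Multiplying over blocks gives the same bound for the partitioned moments $\tau_\pi$, for each $\pi\in NC(r)$. We have $\kappa_r=\sum_\pi\mu(\pi,1_r)\tau_\pi$. There are at most $4^r$ terms, and $|\mu(\pi,1_r)|\le4^r$ (see \cite{NS}). The triangle inequality in $\ell^2$ now gives
\begin{equation}\label{oneblock}
 \sum_{i_1,\dots,i_r}|\kappa_r(u_{i_1},\dots,u_{i_r})|^2\le C_0^r .
\end{equation}

We pass to $x$ using the freeness of the $Q_l$. A cumulant of $x$ involving only the $\zeta_\beta$ equals $L$ times the corresponding cumulant of $u$. A cumulant involving some $h_{l,a}$ vanishes unless all its $h$-entries have the same index $l$. In that case it equals the corresponding cumulant of $u$, and there are $L$ choices of $l$. Thus \eqref{oneblock} yields
\[
 \sum_{i_1,\dots,i_r}|\kappa_r(x_{i_1},\dots,x_{i_r})|^2\le L^2C_0^r .
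\]
Apply Theorem \ref{T:kernel}(3) to the tuple $\sigma x$, with $\cN=W^*(\sigma x+s)$. Since $\tau(\zeta_\beta)=0$,
\[
 \sum_\beta\|E_\cN(\zeta_\beta)\|_2^2\le L^2\sum_{r\ge1}\sigma^{2r}C_0^{r+1}
 =\frac{\sigma^2C_0^2}{1-\sigma^2C_0}\,L^2\le\frac{L^2}2 .
\]
As $\sum_\beta\|\zeta_\beta\|_2^2=L^2$, the result follows.
\end{proof}

\begin{proof}[Proof of statement (1) in Theorem \ref{T:main}]
Fix $j\ge j_0$ and $\eps\ge\rho_j/\sigma_0$, and put $\sigma=\rho_j/\eps$. Let $\cN_1$ be the algebra generated by
\[
 M^{(j)},\quad S_1,\ S_2,\ S_3,\quad \sigma A_j+S_4,\quad \sigma Z_{j,i}+S_{4+i}\quad(1\le i\le n).
\]
The algebra $M^{(j)}$ contains $F_1,F_2,F_3$, as well as $A-\rho_jA_j$ and each $Z_i-\rho_jZ_{j,i}$. Hence $\cN_1\supset W^*(X+\eps S)$.

Take coordinates with respect to $B_j$. Let $x$ be the tuple of Proposition \ref{P:hard} in $P_j$. Let $s$ consist of the matching coordinates $S_{4,\alpha(l,a)}$ and $S_{4+i,\alpha}$. Then $\cN_1^\flat$ is generated by $\sigma x+s$, by $(M^{(j)})^\flat$, and by the remaining coordinates of $S$. By \eqref{split}, the last two together are free from $P_j\vee W^*(s)$. So by (F1) the distance from $\zeta^{(j)}_{i,\alpha}$ to $\cN_1^\flat$ equals its distance to $W^*(\sigma x+s)$. Using \eqref{Psi}, \eqref{coord} and Proposition \ref{P:hard}, we obtain
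\[
 \Psi_X(\eps)\ge\sigma^2\sum_i\dist_2(Z_{j,i},\cN_1)^2
 =\frac{\sigma^2}{N_j^2}\sum_{i,\alpha}\dist_2(\zeta^{(j)}_{i,\alpha},\cN_1^\flat)^2
 \ge\frac{n\rho_j^2}{2\eps^2}.
\]

It follows that the integral of $\Psi_X(t)\,dt/t$ over $[\rho_j/\sigma_0,\,2\rho_j/\sigma_0]$ is at least $3n\sigma_0^2/16$. These intervals are disjoint. Since $\rho_j=2^{-40j}$, the number of them contained in $[\eps,1]$ is $|\log\eps|/(40\log2)+O(1)$. This proves the integral estimate with $c=3\sigma_0^2/(640\log2)$. The bound on $\delta^*(X)$ follows from \eqref{deltaPsi}.
\end{proof}

\section{Property (T) and the upper bound}\label{S:T}

\subsection{Bimodules of small size}

Let $\cN_0$ be a subalgebra of $\cM$. We say that a closed $\cN_0$--$\cN_0$ sub-bimodule $\cK$ of $L^2(\cM)$ has \textbf{size at most} $\theta$ if it is generated by countably many vectors $\xi_a=f_a\xi_af_a'$, where $f_a,f_a'\in\cN_0$ are projections with $\sum_a\tau(f_a)\tau(f_a')\le\theta$. A signal lying in such a bimodule can be filtered out at small cost, whatever its norm.

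\begin{proposition}\label{P:rank}
Let $\cN_0\subset\cN\subset\cM$, and let $s_1,\dots,s_n\in\cM$ be a semicircular family free from $\cN_0$. Suppose that $Z_i+\eps s_i\in\cN$ for each $i$, and that the $\cN_0$-bimodule $\cK$ has size at most $\theta$. Then
\[
 \Big(\sum_i\dist_2(s_i,\cN)^2\Big)^{1/2}\le\sqrt\theta+\frac1\eps\Big(\sum_i\dist_2(Z_i,\cK)^2\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $\cA=\cN_0\,\overline\otimes\,\cN_0^\op$. Let $\cH_c$ be the largest closed sub-bimodule of $L^2(\cM)$ on which the bimodule action extends to a normal representation of $\cA$. Let $\Pi$ be the orthogonal projection onto $\cH_c$. By polar decomposition, every bounded bimodule map of $L^2(\cM)$ preserves $\cH_c$. Hence $\Pi$ commutes with the projection onto any closed sub-bimodule, in particular onto $\cK$ and onto $L^2(\cN)$.

Freeness gives $\langle as_ib,s_{i'}\rangle=\delta_{i,i'}\tau(a)\tau(b)$ for $a,b\in\cN_0$. Thus $s=(s_i)$ lies in $\cH_c^n$, and $\|qs\|^2=(\Tr_n\otimes\tau)(q)$ for every projection $q\in M_n(\cA)$.

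The $\cA$-module $\Pi\cK$ is generated by the vectors $\Pi\xi_a$, which are fixed by the projections $f_a\otimes f_a'^{\,\op}$. Hence its von Neumann dimension is at most $\theta$. Let $R_i$ be the point of $\cK$ nearest to $Z_i$. Let $q\in M_n(\cA)$ be the support of the normal positive functional $a\mapsto\langle a\,\Pi R,\Pi R\rangle$, and let $G$ be the density of this functional with respect to $\Tr_n\otimes\tau$. The map $\sum a_i\Pi R_i\mapsto(a_1,\dots,a_n)G^{1/2}$ is isometric. It identifies the closed $\cA$-span of the $\Pi R_i$ with $L^2(\cA)^{1\times n}q$. Therefore $(\Tr_n\otimes\tau)(q)\le\theta$.

Since $(1-q)\Pi R=0$, we have
\[
 (1-q)\Pi(Z+\eps s)=\eps s-\eps qs+(1-q)\Pi(Z-R).
\]
The left side belongs to $L^2(\cN)^n$, and $\|qs\|\le\sqrt\theta$. Dividing by $\eps$ gives the result.
\end{proof}

\subsection{Subalgebras which almost contain the generators}

\begin{proposition}\label{P:rigid}
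Let $\cR=P(L)*\cR_0$, and let $\cD$ be a subalgebra of $\cR$ such that $\dist_\infty(h_{l,a},\cD)<d$ for all $l$ and $a$. Let $0<\eta\le\frac12$. Then there are countably many vectors $\xi_a=\xi_af_a$ in $L^2(\cR)$, where $f_a\in\cD$ are projections with $\sum_a\tau(f_a)\le L/\eta$, such that the closed right $\cD$-module $\cE$ which they generate satisfies
\[
 \Big(\frac1{L^2}\sum_{\beta=1}^{L^2}\dist_2(\zeta_\beta,\cE+\cE^*)^2\Big)^{1/2}
 \le C\big(d^2+\sqrt L\,\eta\,d\big).
\]
The constant $C$ depends only on $\Gamma$ and $\Sigma$.
\end{proposition}

\begin{proof}
In the first three steps we fix $l$ and identify $Q_l$ with $Q$.

\smallskip
\textbf{1. Averaging the Jones projection.}
Let $e$ be the projection of $L^2(\cR)$ onto $L^2(\cD)$. The basic construction $\langle\cR,e\rangle$ is the commutant of the right action of $\cD$. It carries a semifinite trace with $\Tr(aeb)=\tau(ab)$ for $a,b\in\cR$. For each $g\in\Sigma$ choose $g'\in\cD$ with $\|g-g'\|\le2d$. Then
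\[
 \|geg^*-e\|_{2,\Tr}^2=2\dist_2(g,\cD)^2\le8d^2 .
\]
The group $\Gamma$ acts on $L^2(\langle\cR,e\rangle,\Tr)$ by conjugation. Let $T$ be the projection of $e$ onto the invariant vectors. By \eqref{Kazhdan}, $\|T-e\|_{2,\Tr}\le Cd$.

The operator $T$ is a limit of convex combinations of the $geg^*$, $g\in\Gamma$, both in $\|\cdot\|_{2,\Tr}$ and in the weak operator topology. Hence $0\le T\le1$ and $\Tr T\le1$. Moreover $T$ commutes with the left action of $Q$ and with the right action of $\cD$. Each $geg^*$ sends $a\in\cR\subset L^2(\cR)$ to $gE_\cD(g^*a)$, and the unit ball of $\cR$ is weakly closed in $L^2(\cR)$. So $T$ maps $\cR$ into $\cR$ and is contractive for the operator norm.

Put $y=T(1)$ and $x=1-y$. Then $\|y\|\le1$, and
\begin{equation}\label{x2}
 \|x\|_2=\|(e-T)e\|_{2,\Tr}\le Cd .
\end{equation}

\smallskip
\textbf{2. An $L^4$ estimate.}
For $g\in\Sigma$ we have $gy=T(g)$ and $yg'=T(g')$. Therefore
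\[
 \|gxg^*-x\|=\|gy-yg\|\le\|T(g-g')\|+\|y(g'-g)\|\le4d .
\]
It follows that $\|gx^*xg^*-x^*x\|_2\le8d\|x\|_2$. By (F2), and because the nontrivial conjugacy classes of $\Gamma$ are infinite, the only vectors of $L^2(\cR)$ fixed under conjugation by $\Gamma$ are the scalars. So \eqref{Kazhdan} and \eqref{x2} give
\begin{equation}\label{x4}
 \|x\|_4^2=\|x^*x\|_2\le\tau(x^*x)+8C_\Gamma d\|x\|_2\le Cd^2 .
\end{equation}

\smallskip
\textbf{3. A module of finite dimension.}
Let $\Pi$ be the spectral projection of $T$ for $[\eta,1]$. Its range is a right $\cD$-module of dimension $\Tr\Pi\le1/\eta$. This module is isomorphic to $\bigoplus_af_aL^2(\cD)$ for projections $f_a\in\cD$ with $\sum_a\tau(f_a)\le1/\eta$. Let $\cE_l$ be the closure of $(1-\frac12y^*)\,{\rm Ran}\,\Pi$. It is generated as a right $\cD$-module by vectors $\xi_a=\xi_af_a$.

Since $\eta\le\frac12$ and $x=(1-T)(1)$, the spectral theorem gives
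\[
 \|(1-\Pi)y\|_2\le\eta\,\|(1-\Pi)(1)\|_2\le2\eta\|x\|_2\le C\eta d .
\]
Let $v=v_{l,\beta}$. As $\Pi$ commutes with $v$, the vector $vy$ lies within $C\eta d$ of ${\rm Ran}\,\Pi$. Now use the identity
\[
 v-x^*vx=(1-\tfrac12y^*)vy+\big((1-\tfrac12y^*)vy\big)^* .
\]
It shows that $\dist_2(v-x^*vx,\ \cE_l+\cE_l^*)\le C\eta d$.

\smallskip
\textbf{4. Summation over $l$.}
Write $x_l$ for the element $x$ belonging to $Q_l$, and let $\cE$ be the closed span of the $\cE_l$. Put $r_\beta=L^{-1/2}\sum_lx_l^*v_{l,\beta}x_l$. By Step 3,
\[
 \dist_2(\zeta_\beta,\cE+\cE^*)\le\|r_\beta\|_2+C\sqrt L\,\eta d .
\]
With $w_{l',l}=x_{l'}x_l^*$ we have
\[
 \sum_\beta\|r_\beta\|_2^2=\frac1L\sum_{l,l'}\Big\langle\sum_\beta v_{l',\beta}\,w_{l',l}\,v_{l,\beta},\ w_{l',l}\Big\rangle ,
\]
and $\|w_{l',l}\|_2\le Cd^2$ by \eqref{x4}. Consider the operator $w\mapsto\sum_\beta v_{l',\beta}wv_{l,\beta}$ on $L^2(\cR)$. For $l=l'$ its norm is at most $4L^2$, by the triangle inequality. For $l\ne l'$ its norm is at most $4L$, by (F2) and (F3). Hence
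\[
 \sum_\beta\|r_\beta\|_2^2\le\frac1L\big(L\cdot4L^2+L^2\cdot4L\big)\,Cd^4=8CL^2d^4 ,
\]
which completes the proof.
\end{proof}

\subsection{Recovery of the matrix coordinates}

We use the following theorem of Christensen \cite[Theorem 4.3]{Chr80}. {\em Let $\cB$ be an injective von Neumann algebra, and suppose that each element of its unit ball is within norm distance $t<1/100$ of a von Neumann algebra $\cN_0$. Then there is a unitary $u\in\cB\vee\cN_0$ with $u\cB u^*\subset\cN_0$ and $\|u-1\|\le150t$.}

We return to the tuple of Subsection \ref{S:constr}. For $\gamma>0$ put
\begin{equation}\label{N0}
 \cN_0=W^*\big(F_1+\tfrac\gamma2S_1,\ F_2+\tfrac\gamma2S_2,\ F_3+\tfrac\gamma2S_3,\ A+\tfrac\gamma2S_4\big).
\end{equation}
From now on the constants $C$ may depend on $n$, but not on $j$ or $\gamma$.

\begin{proposition}\label{P:frame}
Let $j\ge j_0$ and suppose that $\gamma\le\rho_j$. Then there is a unitary $u_j\in\cM$ such that:
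\begin{enumerate}
\item $\|u_j-1\|\le CN_j^4\gamma$, and $B_j\subset u_j^*\cN_0u_j$;
\item the algebra $\cD_j=B_j'\cap u_j^*\cN_0u_j$ satisfies $\dist_\infty(h^{(j)}_{l,a},\cD_j)<C\gamma/\rho_j$ for all $l$ and $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $N=N_j$, so that $\gamma\le N^{-10}$. We have $0\le F_1\le\frac43N^{-2}$ on $N\bbZ_2$ and $F_1\ge4N^{-2}$ elsewhere. Thus $p_j$ is the Riesz projection of $F_1$ for the circle $|z|=\frac83N^{-2}$. Let $\widetilde p\in\cN_0$ be the Riesz projection of $F_1+\frac\gamma2S_1$ for the same circle. The resolvent identity gives $\|\widetilde p-p_j\|\le3N^2\gamma$.

Also $\dist_\infty(U,\cN_0)\le2\gamma$, so the contraction $E_{\cN_0}(U)$ lies within $4\gamma$ of $U$. Hence each matrix unit $U^ap_jU^{-b}$ lies within $3N^2\gamma+8N\gamma\le4N^2\gamma$ of $\cN_0$. The unit ball of $B_j$ therefore lies within $4N^4\gamma<1/100$ of $\cN_0$. Christensen's theorem gives a unitary $u=u_j$ satisfying (1).

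Put $q=q_j$ and $A'=A-\rho_jA_j$. Since $qA'=A'q=0$, we have
\[
 qu^*A'uq=q(u-1)^*A'(u-1)q .
\]
Consequently the element $Y=qu^*(A+\frac\gamma2S_4)uq$ of $u^*\cN_0u$ has the form
\[
 Y=\rho_jA_j+\tfrac\gamma2\,qS_4q+R,
\]
where
\[
 \|R\|\le2\|u-1\|\big(\rho_j\|A_j\|+\gamma\big)+\|u-1\|^2\|A\|
 \le C\gamma\big(N^5\rho_j+N^8\gamma\big)\le C\gamma N^{-2}.
\]
Take the coordinate with index $\alpha=\alpha(l,a)$. Since $b_{j,\alpha}=qb_{j,\alpha}q$, we get
\[
 Y_\alpha=\rho_jh^{(j)}_{l,a}+\tfrac\gamma2S_{4,\alpha}+R_\alpha .
\]
Here $Y_\alpha\in\cD_j$. Moreover $\|S_{4,\alpha}\|=2$ by (F5), and $\|R_\alpha\|\le C\gamma$ by \eqref{coord}. This proves (2).
\end{proof}

\begin{proof}[Proof of statement (2) in Theorem \ref{T:main}]
Fix $\lambda,\eps>0$ and put $\gamma=2\eps/\lambda$. The algebra $\cN=W^*(X^\lambda+\eps S)$ contains the algebra $\cN_0$ of \eqref{N0}. The family $S_5,\dots,S_{n+4}$ is free from $\cN_0$. Put $d_j=\gamma/\rho_j$, and let $J$ be the finite set of those $j\ge j_0$ for which $d_j\le1$.

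Let $j\in J$, and take $u_j$ and $\cD_j$ from Proposition \ref{P:frame}. In view of \eqref{split}, Proposition \ref{P:rigid} applies to $\cD_j\subset B_j'\cap\cM$, with $d=Cd_j$ and $\eta=8^{-j}$. It gives a right $\cD_j$-module $\cE_j$ with generators $\xi_{j,a}=\xi_{j,a}f_{j,a}$.

Let $\cK$ be the closed $\cN_0$-bimodule generated by all the vectors $u_jp_j\xi_{j,a}u_j^*$, for $j\in J$, and by their adjoints. Such a vector is supported on the left by $u_jp_ju_j^*$ and on the right by $u_jp_jf_{j,a}u_j^*$. These projections lie in $\cN_0$ and have traces $1/N_j$ and $\tau(f_{j,a})/N_j$. Hence the size of $\cK$ is at most
\[
 \sum_{j\in J}\frac{2\cdot8^jL_j}{N_j^2}\le2\nu\sum_{j\ge j_0}2^{-j}\le\frac14 .
\]

For $j\in J$, the bimodule $\cK$ contains $u_j\big(B_j\otimes(\cE_j+\cE_j^*)\big)u_j^*$, because $B_jp_jB_j$ spans $B_j$. Note that $\sqrt{L_j}\,8^{-j}=\sqrt\nu\,2^{-j}$. Thus \eqref{coord} and Proposition \ref{P:rigid} give
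\[
 \Big(\sum_i\dist_2(u_jZ_{j,i}u_j^*,\cK)^2\Big)^{1/2}\le C\big(d_j^2+2^{-j}d_j\big).
\]
Furthermore $\|Z_{j,i}-u_jZ_{j,i}u_j^*\|_2\le2\|u_j-1\|\le CN_j^4\gamma$. Multiplying by $\rho_j$ and using $\rho_jd_j=\gamma$, we obtain
\[
 \Big(\sum_i\dist_2(\rho_jZ_{j,i},\cK)^2\Big)^{1/2}\le C\gamma\big(d_j+2^{-j}+N_j^{-6}\big)\qquad(j\in J).
\]
The numbers $d_j$, $j\in J$, form a geometric progression with ratio $2^{40}$ and are at most $1$. So the right sides sum to at most $C\gamma$. For $j\notin J$ we have $\rho_j<\gamma$, and these terms contribute at most $\nu\sum_{j\notin J}\rho_j\le2\nu\gamma$. Altogether
\[
 \Big(\sum_i\dist_2(Z_i,\cK)^2\Big)^{1/2}\le C_1\gamma=\frac{2C_1\eps}\lambda ,
\]
with $C_1$ independent of $\eps$ and $\lambda$.

Each of $S_1,\dots,S_4$ contributes at most $1$ to \eqref{Psi}. Proposition \ref{P:rank} applies to the remaining terms and gives
\[
 \Psi_{X^\lambda}(\eps)\le4+\Big(\frac12+\frac{2C_1}\lambda\Big)^2 .
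\]
This is at most $5$ for $\lambda\ge\lambda_0=\max\{1,4C_1\}$. The bound on $\delta^*(X^\lambda)$ follows from \eqref{deltaPsi}.
\end{proof}

\section{Consequences}\label{S:cons}

In this section $X$ is the tuple of Theorem \ref{T:main}, and $n$ is so large that $cn>5$.

\begin{corollary}
The algebra $W^*(X)$ is embeddable, and
\[
 1\le\delta_0(X)\le5<cn\le\delta^*(X).
\]
\end{corollary}

\begin{proof}
The algebra is embeddable and contains the diffuse algebra $W^*(F_1)$, so $\delta_0(X)\ge1$ by \cite{Jung}. By the algebraic invariance of $\delta_0$ \cite{VIMRN} and the inequality $\delta_0\le\delta^*$ \cite{BCG}, we have $\delta_0(X)=\delta_0(X^{\lambda_0})\le\delta^*(X^{\lambda_0})\le5$.
\end{proof}

\begin{corollary}
As $\lambda$ ranges over $[1,\lambda_0]$, the dimension $\delta^*(X^\lambda)$ takes every value in $[5,cn]$.
\end{corollary}

\begin{proof}
Increasing the noise in any entry amounts to adding a further free semicircular element. By (F1), this cannot decrease the $L^2$-distance from an entry of $X$ to the algebra generated by the perturbed tuple. So for $t\ge1$ the second formula in \eqref{Psi} gives
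\[
 \Psi_{X^{t\lambda}}(\eps)\le t^2\,\Psi_{X^\lambda}(\eps),\qquad
 \Psi_{X^\lambda}(\eps/t)\le t^2\,\Psi_{X^{t\lambda}}(\eps).
\]
By \eqref{deltaPsi}, it follows that $t^{-2}\delta^*(X^\lambda)\le\delta^*(X^{t\lambda})\le t^2\delta^*(X^\lambda)$. Thus $\delta^*(X^\lambda)$ is continuous in $\lambda$, and the intermediate value theorem applies.
\end{proof}

The microstates entropy satisfies $\chi(DY)=\chi(Y)+\log|\det D|$ for invertible real matrices $D$ \cite{V2}. For $\chi^*$ this formula does not hold even up to an error depending on $D$.

\begin{corollary}
Let $D={\rm diag}(\lambda_0,\lambda_0,\lambda_0,\lambda_0,1,\dots,1)$ and $Y_\eps=X+\eps S$. Then
\[
 \chi^*(Y_\eps)-\chi^*(DY_\eps)\ge(cn-5)|\log\eps|-O(1)\quad\text{as }\eps\to0 .
\]
\end{corollary}

\begin{proof}
The law of $X^{\lambda_0}+\lambda_0\eps S$ is obtained from that of $DY_\eps$ by adding free semicircular elements to the last $n$ entries. Adding a free tuple does not increase $\Phi^*$ \cite{V5}. So \eqref{chi} gives $\chi^*(DY_\eps)\le\chi^*(X^{\lambda_0}+\lambda_0\eps S)$. Now combine \eqref{chiPsi} with the two statements of Theorem \ref{T:main}.
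\end{proof}

\begin{remark}
The estimates of Theorem \ref{T:main} hold for all small $\eps$, and not merely along a sequence. Hence the conclusion is unchanged if the upper limit in \eqref{defdelta} is replaced by a lower limit or by a limit along an ultrafilter. It also holds for the variant
\[
 \delta^\star(X)=m-\liminf_{t\to0}t\,\Phi^*(X+\sqrt t\,S)=\limsup_{\eps\to0}\Psi_X(\eps)
\]
considered in \cite{CS}.
\end{remark}

\end{document}
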